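\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Finitely many deformation families]{Triply periodic minimal surfaces of any given genus form finitely many deformation families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
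We prove that, for every $g\ge3$, the embedded triply periodic minimal surfaces of genus $g$ form only finitely many deformation families. In fact their moduli space, taken over all lattices and with no bound on the area, is homeomorphic to a semialgebraic set. As an application, we count the surfaces in a given flat 3-torus of volume $V$. Up to deformation within the torus, the number of those with genus $g$ and area at most $A$ is asymptotic to $c_gA^3/V^2$, where $c_g>0$ does not depend on the torus.
\end{abstract}

\maketitle

\section{Introduction}

New families of embedded triply periodic minimal surfaces (TPMS) have been appearing for a century and a half, and they still appear in the smallest genus. This paper shows that in each genus the supply is finite.

For several classes of singly and doubly periodic minimal surfaces of small genus, the moduli space is completely known \cite{PRT,PT}. The triply periodic case is more complicated. In genus 3, the 5-dimensional family of Meeks \cite{Meeks} misses Schwarz' H surfaces, Schoen's gyroid, and the families of \cite{CW,CW2,Chen}. Chen and Weber \cite{CW} showed that their family $\mathrm{o}\Delta$ branches off the Meeks family, so that the moduli space is singular, and they raised the question of its global structure. In higher genus there are many constructions, notably that of Traizet \cite{Traizet}. To our knowledge, no published result excludes infinitely many families in any one genus.

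\medskip

By a \emph{TPMS of genus $g\ge3$} we mean a lattice $\Lambda\subset\R^3$ together with a closed, connected, orientable, embedded minimal surface $\Sigma\subset\R^3/\Lambda$ of genus $g$. The lattice need not be the full translation group of the lifted surface. We write $\cX_g$ for the space of all TPMS of genus $g$ up to congruence and dilation, with the topology of smooth convergence of lattices and surfaces. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $g\ge3$, the space $\cX_g$ is homeomorphic to a semialgebraic set. In particular, it has finitely many connected components, each of them path connected. Its homology is finitely generated, and its singularities have finitely many topological types.
\end{theorem}

The proof also allows us to count surfaces in a fixed flat torus $T$. We call a connected component of the space of genus $g$ TPMS in $T$ a \emph{class}. For instance, a surface whose only Jacobi fields come from translations forms a class with its translates. The area is constant on each class. Let $Z_g(T,A)$ be the number of classes of area at most $A$.

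\begin{theorem}\label{thm:count}
For every $g\ge3$ there is a constant $0<c_g<\infty$ such that, for every flat 3-torus $T$,
\[
Z_g(T,A)\sim c_g\,\frac{A^3}{\operatorname{vol}(T)^2}\qquad\text{as }A\to\infty.
\]
\end{theorem}

\medskip

Let us place these results in context.

In a fixed torus, bounds on genus and area give compactness; compare \cite{CS,Meeks}. But Traizet \cite{Traizet} proved that every flat 3-torus contains TPMS of every genus $g\ge3$ with arbitrarily large area. Theorem~\ref{thm:count} gives the exact order of growth of their number, and shows that the leading term does not see the shape of the torus. When the lattice varies as well, the surfaces can also degenerate to saddle towers, helicoids, doubly periodic surfaces and more, on many scales at once. Generic limits in genus 3 are studied in \cite{EFS}.

The obstacle to finiteness is arithmetic. A TPMS must solve a period problem, which prescribes a homomorphism from $H_1(\Sigma,\Z)$ onto $\Z^3$. There are infinitely many such problems, and for immersed surfaces infinitely many do have solutions, already in the associate family of Schwarz' P surface. We prove that \emph{embedded} surfaces solve only finitely many of them. The solution set of each one is then tame, because period integrals are definable in an o-minimal structure.

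The use of o-minimality for periods is borrowed from Hodge theory \cite{BKT}. Our description of limits follows ideas from \cite{Ros,BCGGM}, and the surgery in Section~\ref{sec:periods} is a version of that in \cite{CKM}. The new step is the bound on the periods. It is obtained by compactness, so it gives no explicit number of families. In particular, we do not decide the conjecture of \cite{CW} that the set $\cN$ of non-Meeks surfaces of genus 3 is connected and smooth, although we do show that $\cN$ has finitely many components.

\medskip

The paper proceeds as follows.

In Section~\ref{sec:families} we set up the period problems and reduce Theorem~\ref{thm:main} to a statement about sequences.

In Section~\ref{sec:limits} we describe how a sequence of TPMS can degenerate, and arrive at three cases.

Section~\ref{sec:periods} bounds the periods in each case, which completes the proof of Theorem~\ref{thm:main}.

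Section~\ref{sec:count} deals with surfaces of large area in a fixed torus and proves Theorem~\ref{thm:count}.

\section{Weierstrass Data and Definable Families}\label{sec:families}

Once oriented, a TPMS $\Sigma$ of genus $g$ is a Riemann surface, embedded by
\[
X=\re\int\Phi,\qquad \Phi=\big(1-G^2,\ i(1+G^2),\ 2G\big)\,\omega .
\]
Here $\Phi$ is a triple of holomorphic 1-forms without common zeros, and the Gauss map $G$, which we identify with the unit normal, has degree $g-1$. The preimage $\tilde\Sigma\subset\R^3$ is connected by the strong half-space theorem \cite{HM}. Hence the \emph{period map}
\[
p:H_1(\Sigma,\Z)\to\Lambda,\qquad p(\gamma)=\re\int_\gamma\Phi,
\]
is onto.

We say \emph{definable} for definable in the structure $\R_{\mathrm{an},\exp}$. Its sets are described by first order formulas in polynomials, the real exponential, and analytic functions restricted to compact boxes. This structure is o-minimal \cite{DM}, and we use the following consequences \cite{Dries}.
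\begin{itemize}
\item A definable set is homeomorphic to a semialgebraic set. It has finitely many components, each definable and connected by piecewise $C^1$ paths. If it is countable, it is finite.
\item In a definable family, the dimension of the fibres is definable. The components of the fibres are bounded in number and form a definable family.
\item A definable function is continuous outside a closed null set.
\end{itemize}

\medskip

Consider the universal deformation of a stable curve of genus $g$ with $3(g-1)$ marked points \cite{ACG}. Its base has coordinates $(s,t)$, with one coordinate $t_e$ for each node $e$, and near $e$ the family is given by $z_ew_e=t_e$. We call a small closed polydisc $U$ in these coordinates a \emph{chart}. Fix countably many charts such that every stable pointed curve of this type is the fibre over an interior point of the form $(s,0)$ of one of them.

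Write $t_e=\exp\theta_e$ with $0\le\im\theta_e\le2\pi$. The parameters $(s,\theta)$ range over a convex set, so the first homology groups of the smooth fibres are all identified with one group $H\cong\Z^{2g}$. We describe holomorphic 1-forms on the fibres by their coefficients in a holomorphic frame of the Hodge bundle over $U$.

For a chart $U$ and a surjection $\rho:H\to\Z^3$, the \emph{basic family} $\cF(U,\rho)$ is the set of all $(s,\theta,\Phi,B)$ such that
\begin{enumerate}
\item $\Phi\cdot\Phi=0$ and $\Phi$ has no zeros;
\item $B\in GL_3(\R)$ and $\re\int_\gamma\Phi=B\rho(\gamma)$ for all $\gamma\in H$;
\item the resulting immersion into $\R^3/B\Z^3$ is an embedding.
\end{enumerate}
Such a point \emph{represents} a TPMS, up to translation, together with a basis $B$ of its lattice. There are countably many basic families, and each is invariant under orthogonal maps and dilations.

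\begin{lemma}\label{lem:definable}
Basic families are definable. On a finite union of them, the following are also definable: the area; the energy $\cE(\xi)=\int_\Sigma|d(\xi\circ X)|^2$ of a linear form $\xi$; and, for $O\in O(3)$, the relation that $\tilde\Sigma'$ is a translate of $O\tilde\Sigma$.
\end{lemma}

\begin{proof}
Cover the total space over $U$ by finitely many compact coordinate boxes. Away from the nodes, the forms of the frame have holomorphic primitives. Near a node they are holomorphic multiples of $dz/z$, and have primitives $f_0(s,t)\log z+f_1$, with $f_0$ and $f_1$ holomorphic on the box. If we restrict $\arg z$ to $[0,2\pi]$, all these functions are definable. So are the periods, which are finite sums of their values.

Hence (1) and (2) define a definable set. Condition (3) is open in this set. It is also closed, by Lemma~\ref{lem:curved} below applied to a convergent sequence. So it selects a union of components.

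Area and energy are polynomials in the periods, by Riemann's bilinear relations. Finally, each box gives a definable piece of a translate of $\tilde\Sigma$. By unique continuation, $\tilde\Sigma'$ is a translate of $O\tilde\Sigma$ if and only if some piece of the first meets a translate of some piece of the second in a set of dimension 2.
\end{proof}

The precise form of our finiteness result is the following.

\begin{theorem}\label{thm:finite}
Finitely many basic families represent all TPMS of genus $g$.
\end{theorem}

If this were false, we could enumerate the basic families and choose $\Sigma_n$ represented in none of the first $n$. So the theorem follows from the next proposition, whose proof occupies Sections~\ref{sec:limits} and~\ref{sec:periods}.

\begin{proposition}\label{prop:sequence}
Every sequence of TPMS of genus $g$ has a subsequence that is represented in a single basic family.
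\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cP$ be the disjoint union of the families of Theorem~\ref{thm:finite}, restricted to $|\det B|=1$. The natural map $q:\cP\to\cX_g$ is continuous and onto.

It is also proper. Indeed, suppose that the surfaces represented by a sequence in $\cP$ converge after congruences. Along a subsequence, their Riemann surfaces and Weierstrass data then converge. So the $t_e$ stay away from zero and the coefficients of $\Phi$ are bounded. The parameters therefore subconverge to a point representing the limit.

Next, the equivalence relation defined by $q$ is definable. Consider the triples consisting of two points of $\cP$ and $O\in O(3)$ for which $\tilde\Sigma'$ is a translate of $O\tilde\Sigma$. Then $OB\Z^3$ and $B'\Z^3$ have finite index in the translation group of $\tilde\Sigma'$, so the matrix $B'^{-1}OB$ is rational. These matrices form a countable definable set, hence a finite one. Thus the condition $B'^{-1}OB\in GL_3(\Z)$ is definable.

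A definable equivalence relation whose projection to $\cP$ is proper consists of the fibres of a proper continuous definable map onto a definable set \cite[Ch.~10, (2.15)]{Dries}. This map and $q$ are both quotient maps. So $\cX_g$ is homeomorphic to a definable set, and hence to a semialgebraic one.
\end{proof}

\begin{remark}
In genus 3 one has $\omega=dG/\sqrt{P(G)}$ for a polynomial $P$, and the Meeks family is given by a semialgebraic condition on $P$. So $\cN$ corresponds to a definable subset of $\cP$, and has finitely many components.
\end{remark}

\section{Limits of the Weierstrass Data}\label{sec:limits}

In this section and the next, $(\Lambda_n,\Sigma_n)$ is a sequence of TPMS of genus $g$. We scale so that the shortest non-zero vector of $\Lambda_n$ has length 1, and put $T_n=\R^3/\Lambda_n$. We pass to subsequences freely, take $n$ large, and often omit the index $n$. The word ``bounded'' and the symbols $O(\cdot)$ and $\asymp$ refer to constants independent of $n$. We may assume that $\Lambda_n$ converges to a discrete group $\Gamma\ne0$.

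By Gromov compactness \cite{Hummel}, the Gauss maps $G_n$ converge to a stable map $G:Y\to S^2$ from a connected nodal curve. We write $Y_v$ for the normalized components of $Y$, and $Y_v^*$ for $Y_v$ without the nodes. We call $v$ \emph{flat} if $G$ is constant on $Y_v$, and \emph{curved} otherwise. Stability means that a flat sphere carries at least three nodes. We choose coordinates so that $\infty$ is a generic value of $G$.

Mark the preimages of three generic values. Then $\Sigma_n$ becomes the fibre over $(s_n,t_n)\to(s,0)$ in one of our charts, and we get period maps $p_n:H\to\Lambda_n$. We may assume that each $\im\theta_e$ converges.

For small $\varepsilon>0$, we cut $\Sigma_n$ into the \emph{necks} $\{|z_e|,|w_e|\le\varepsilon\}$ and the \emph{thick parts} $K_v$, which converge to compact subdomains of $Y_v^*$. Let $F$ be the union of the necks and the flat thick parts. Given $\delta>0$, we choose $\varepsilon$ so that on each component of $F$ the normal stays within $\delta$ of a constant. This constant is $G(e)$ for any neck $e$ in the component. The number $\delta$ will be small in terms of the limit data and independent of $n$.

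\begin{lemma}\label{lem:scales}
There are scales $r_v=r_{v,n}>0$ such that $\Phi_n/r_v$ converges on $Y_v^*$ to a triple $\Phi_v$ that has no zeros there and is meromorphic on $Y_v$.
\end{lemma}

\begin{proof}
Near $Y$, choose a meromorphic section $\omega^0$ of the relative dualizing sheaf that is finite and non-zero at the nodes and generically on each component. The zeros of $\omega_n$ are the poles of $G_n$. So the functions $f_n=\omega_n/\omega^0$ have bounded degree, and their zeros and poles accumulate only on a finite set disjoint from the nodes.

Choose $r_v$ so that $|f_n|/r_v=1$ at a fixed point of $Y_v^*$ outside this set. Holomorphic functions that omit $0$ and take the value $1$ boundedly often form a normal family, by Montel's theorem. So $f_n/r_v$ converges outside the finite set. The limit is a non-zero constant or takes each value boundedly often, so it has no essential singularity. By the maximum principle, $\omega_n/r_v$ converges on all of $Y_v^*$. By Hurwitz's theorem, the limit vanishes exactly at the poles of $G$, to second order.
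\end{proof}

We may assume that all ratios of scales converge in $[0,\infty]$.

\begin{lemma}\label{lem:necks}
Each neck $e$ is of one of two types.
\begin{enumerate}
\item A \emph{cone}. On one side $\Phi_v$ has a pole of order at least 2, and on the other side $\Phi_{v'}$ has no pole. Moreover $r_v/r_{v'}\to0$, and radial arcs across the neck have length $O(r_{v'})$.
\item A \emph{cylinder}. There are simple poles on both sides. The period $\lambda_e$ of the core circle satisfies $|\lambda_e|\asymp r_v\asymp r_{v'}$, and
\begin{equation}\label{eq:cylinder}
X=\mathrm{const}+u_e\log|z|+\lambda_e\frac{\arg z}{2\pi}+O(|\lambda_e|),\qquad u_e\perp\lambda_e,\quad |u_e|\asymp|\lambda_e|.
\end{equation}
The directions of $u_e$ and $\lambda_e$ become orthogonal to $G(e)$. Radial arcs have length $\ell_e\asymp|\lambda_e|\,\big|\log|t_e|\big|$, and the area is $\asymp|\lambda_e|\ell_e$.
\end{enumerate}
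In both cases, the direction of a radial arc in $\R^3$ varies by $O(\varepsilon)$.
\end{lemma}

\begin{proof}
On a neck of fixed size, $\omega_n$ has no zeros. So $\omega_n=z^ke^{h}dz/z$ with $h$ holomorphic and $k\in\Z$ independent of $n$. The functions $zh'$ and $zG_n'$ have no constant Laurent coefficient, and they are bounded on both boundary circles by Lemma~\ref{lem:scales}. Hence they are $O(|z|+|w|)$. Integrating from $z=\sqrt{t_e}$ gives
\[
\Phi_n=z^k\Big(\Psi_0+O\big(|\Psi_0|(|z|+|w|)\big)\Big)\frac{dz}{z},\qquad\Psi_0\cdot\Psi_0=0 .
\]
This proves the last claim, and gives (1) if $k\neq0$.

If $k=0$, the residue is $\Psi=\Psi_0+O(|\Psi_0|\,|t_e|^{1/2})$, and $X=\mathrm{const}+\re(\Psi\log z)+O(|\Psi_0|)$. We have $\lambda_e=-2\pi\im\Psi$, and we take for $u_e$ the projection of $\re\Psi$ to $\lambda_e^\perp$. The vectors $\re\Psi_0$ and $\im\Psi_0$ are orthogonal and equally long, and $|t_e|^{1/2}\log|t_e|\to0$. So (2) follows.
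\end{proof}

Because $\im\theta_e$ is bounded, each $\gamma\in H$ is represented by a \emph{standard loop}. By this we mean a concatenation of a fixed number of arcs, each of which is either a radial arc across a neck, or an arc in some $K_v$ that converges in $C^1$ to a regular arc. Arcs of the second kind have length $O(r_v)$. After a bounded subdivision, every arc has almost constant direction in $\R^3$.

\medskip

So far we have not used embeddedness. Let $x_v\in\tilde\Sigma_n$ be a lift of a base point of $K_v$.

\begin{lemma}\label{lem:curved}
Let $v$ be curved. Then $r_v=O(1)$, so that $\Lambda_n/r_v$ converges to a discrete group $\Gamma_v$. The surfaces $M_n=(\tilde\Sigma_n-x_v)/r_v$ converge smoothly and with multiplicity one to a connected, properly embedded, non-flat minimal surface $M_v$. The map $X_v=\re\int\Phi_v$ is a diffeomorphism from $Y_v^*$ onto $M_v/\Gamma_v$, and $\Phi_v$ has a pole at every node of $Y_v$.
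\end{lemma}

\begin{proof}
Suppose that $r_v\to\infty$, and let $\zeta$ be the limit of the shortest vectors of $\Lambda_n$. Then every real multiple of $\zeta$ is a limit of periods of $M_n$. Take a point of $Y_v^*$ where $G\perp\zeta$ and $dG\ne0$. Near it, $X_v$ is the graph of a function $f$ over the tangent plane, and $\partial_\zeta f$ has a transversal zero. So the graph crosses its small translates along $\zeta$ transversally. This contradicts the embeddedness of $M_n$.

Let $\mathrm{II}$ be the second fundamental form. The measures $|\mathrm{II}|^2\,d\mathrm{area}$ on $M_n$ converge to a measure with finite mass modulo $\Gamma_v$. By the curvature estimate of Choi and Schoen \cite{CS}, there is a set $S$, finite modulo $\Gamma_v$, outside which $M_n$ converges to a minimal lamination with
\[
|\mathrm{II}|\le C\max\{1,\ 1/\operatorname{dist}(\cdot,S)\}.
\]
This bound implies that the lamination extends across $S$ \cite{MPR}, and the extension has bounded curvature. Complete embedded minimal surfaces of bounded curvature are proper \cite{MR05}. One leaf contains the image of $X_v$ and is not flat. By the strong half-space theorem \cite{HM}, it is the only leaf. We call it $M_v$.

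If the convergence had several sheets, their normalized difference would converge to a positive Jacobi field on $M_v\setminus S$. Then $M_v$ would be stable, hence a plane \cite{FS}. So there is one sheet, and by monotonicity and Allard's theorem the convergence is smooth across $S$.

Now $X_v:Y_v^*\to M_v/\Gamma_v$ is a local isometry and a limit of injective maps, so it is injective. Suppose that $\Phi_v$ has no pole at some node. Then $X_v$ maps a small circle around this node into a small disc of $M_v/\Gamma_v$. The corresponding circle in $\Sigma_n$ bounds a disc of small total curvature, which cannot contain $K_v$. So the part of $Y$ beyond the node is a tree of flat spheres, contrary to stability. Hence all nodes are poles, $Y_v^*$ is complete, and $X_v$ is onto.
\end{proof}

Thus a curved component is either \emph{small}, with $r_v\to0$ and $\Gamma_v=0$, or \emph{periodic}, in which case we take $r_v=1$ and $\Gamma_v=\Gamma$. The surface $M_v/\Gamma_v$ has finite total curvature, and its ends correspond to the nodes. The limit tangent plane at the end $e$ is $G(e)^\perp$, which we call the \emph{plane of $e$}. The following is known about such ends.
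\begin{itemize}
\item If $\Gamma_v=0$, they are graphs over a common plane, with slope tending to zero \cite{JM}.
\item If $\Gamma_v=\Z\lambda$, then either all ends are planar or helicoidal, with planes transversal to $\lambda$, or all are \emph{Scherk ends}, asymptotic to flat half-cylinders of period $\lambda$ \cite{MR93}.
\item If $\Gamma_v$ has rank 2, they are asymptotic to flat half-cylinders that are not parallel to the span of $\Gamma_v$ \cite{MR89}.
\end{itemize}
If $\Gamma_v$ has rank 3, there are no ends, so $Y=Y_v$ and $\Sigma_n$ converges smoothly.

\begin{corollary}\label{cor:cases}
One of the following holds.
\begin{enumerate}
\item[(I)] There is no periodic component, and all nodes have the same plane $\nu^\perp$.
\item[(II)] There is a periodic component, and some primitive $\lambda\in\Gamma$ is transversal to the planes of all nodes.
\item[(III)] There is a periodic component and $\Gamma=\Z\lambda$. All periodic components have Scherk ends, and the planes of all nodes contain $\lambda$.
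\end{enumerate}
\end{corollary}

\begin{proof}
All nodes on a flat or small component have the same plane, and $Y$ is connected. This gives (I) if there is no periodic component. Otherwise, every plane is the plane of an end of a periodic component, which gives (II) if $\Gamma$ has rank at least 2. If $\Gamma=\Z\lambda$, the property of containing $\lambda$ is the same for all nodes of any one component, and hence for all nodes.
\end{proof}

\section{Boundedness of the Periods}\label{sec:periods}

We now prove Proposition~\ref{prop:sequence}. It suffices to show that $\ker p_n\subset H$ is constant along a subsequence, for then $p_n=B_n\rho$ with a fixed $\rho$. We will use repeatedly that homomorphisms from a fixed subgroup of $H$ to $\Z$ are constant along a subsequence if they are bounded on each element.

A basis $(a,b)$ of a plane lattice is \emph{reduced} if $|a|\le|b|$ and $|a\cdot b|\le|a|^2/2$. A positively oriented basis $(a,b,c)$ of a lattice in $\R^3$ is \emph{admissible} if $(a,b)$ is reduced and the orthogonal projection of $c$ to their plane is $y_1a+y_2b$ with $|y_1|,|y_2|\le1/2$. Every primitive sublattice of rank 2 is spanned by the first two vectors of an admissible basis.

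\begin{lemma}\label{lem:size}
Let $\pi$ be the orthogonal projection to a plane $\Pi$ containing a lattice with reduced basis $(a,b)$, all depending on $n$. Let $P$ be a flat thick part or a cylinder. Suppose that $\pi$ is uniformly bi-Lipschitz on the tangent planes of $P$ and induces a map $P\to\Pi/(\Z a+\Z b)$ of bounded multiplicity.

If $P=K_v$, then $r_v=O(|a|)$. If $P$ is a cylinder, then $|\lambda_e|\asymp|a|$, $\pi\lambda_e\in\Z a$ and $\ell_e=O(|b|)$.
\end{lemma}

\begin{proof}
Some disc in $P$ projects bijectively to a round disc in $\Pi$ of radius $\asymp r_v$, respectively $\asymp|\lambda_e|$. By bounded multiplicity, this radius is $O(|a|)$. For a cylinder, $\pi\lambda_e$ is a non-zero lattice vector, so $|\lambda_e|\asymp|a|$. Comparing areas gives $|\lambda_e|\ell_e=O(|a||b|)$, that is, $\ell_e=O(|b|)$. Since $\ell_e/|\lambda_e|\to\infty$, we get $|b|/|a|\to\infty$, and this forces $\pi\lambda_e\in\Z a$.
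\end{proof}

In Cases (I) and (III) we remove the small components by surgery. For small $v$, choose a round solid cylinder of large radius $R$ and height $2R$, with axis normal to the ends of $M_v$. We take $R$ so large that the limit of $K_v$ lies in its inner half, and that in its outer half $M_v$ consists of graphs of slope at most $\delta$ and height at most $\delta R$. Let $Q_v\subset T_n$ be the copy of this cylinder at $x_v$, scaled by $r_v$. In Case (III), we also let $Q_v$, for periodic $v$, be a solid torus of bounded radius and direction $\lambda$ that contains $K_v$.

By Lemma~\ref{lem:curved}, the sets $Q_v$ are embedded, and $\Sigma_n\cap Q_v$ consists only of $K_v$ and collars in the adjacent necks. They are also disjoint. Indeed, if $Q_v$ met $Q_{v'}$ with $r_{v'}=O(r_v)$, then $K_{v'}$ would lie in a part of $\Sigma_n$ converging to a compact subset of $Y_v^*$.

For each small $v$, we replace $\Sigma_n\cap Q_v$ by disjoint graphical discs, the \emph{caps}, one for each end. They are obtained by interpolating, with one cut-off function, between the ordered graphs in the outer half and ordered constants. Their slopes are at most $C\delta$, with $C$ absolute. We denote the resulting closed embedded surface by $\Sigma'$.

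\subsection*{Case (I): a stack of tori}

\begin{proposition}\label{prop:stack}
In Case (I), $\Sigma'$ consists of $N\le g$ tori with the same primitive period lattice $\Lambda'$ of rank 2. Each is a graph of slope at most $C\delta$ over the flat torus spanned by $\Lambda'$. In an admissible basis $(a,b,c)$ with $\Lambda'=\Z a+\Z b$, the coordinates of $p_n(\gamma)$ are bounded for each $\gamma\in H$.
\end{proposition}

\begin{proof}
The normal of $\Sigma'$ is everywhere close to $\pm\nu$. So its preimage in $\R^3$ is a locally finite union of disjoint entire graphs over $\nu^\perp$. Number them by $\Z$ in order of height. Then $\Lambda_n$ acts on the indices by shifts, and the kernel $\Lambda'$ of this action is the stabilizer of every graph. The quotient of a graph by $\Lambda'$ is a component of $\Sigma'$, so it is compact and $\Lambda'$ has rank 2. This proves the first two claims. The shift of a lattice vector is $\pm N$ times its $c$-coordinate.

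Outside the lifts of the $Q_v$, each component of the preimage of $F$ lies in a single graph. The caps in one $Q_v$ belong to consecutive graphs, because $Q_v$ meets no other part of $\Sigma'$. So the index changes by a bounded amount when a standard loop passes through a curved thick part. Hence the $c$-coordinate of $p_n(\gamma)$ is bounded.

Flat thick parts and cylinders lie in $\Sigma'$, so Lemma~\ref{lem:size} applies to them, with $\Pi$ the plane of $\Lambda'$. Thus all scales are $O(|a|)$, and each cylinder has $\lambda_e\in\Z a$ and $\ell_e=O(|b|)$. By Lemma~\ref{lem:necks}, and in particular by $u_e\perp\lambda_e$, we get
\[
|p_n(\gamma)|=O(|b|),\qquad p_n(\gamma)\cdot a=O(|a|^2).
\]
The first estimate bounds the $b$-coordinate, and the second then bounds the $a$-coordinate.
\end{proof}

\subsection*{Case (II): a transversal period}

If $\Gamma$ has rank 3, the lattices and periods converge and there is nothing to prove, so we assume that the rank is 1 or 2. Choose $\lambda_n\in\Lambda_n$ converging to $\lambda$; these vectors are primitive. Let $\pi$ be the orthogonal projection to $\lambda_n^\perp$, let $(a,b)$ be a reduced basis of $\pi\Lambda_n$, and put $\bar T=\lambda_n^\perp/\pi\Lambda_n$. The lattice $\Lambda'=\Lambda_n\cap\pi^{-1}(\Z a)$ has covolume $|a||\lambda_n|\ge\sqrt3/2$, so $|a|$ is bounded below. On $F$, the map $\pi$ is uniformly locally bi-Lipschitz.

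We use orthonormal coordinates with $x_1$ along $a$ and $x_3$ along $\lambda_n$. Then $x_2(\Lambda_n)=h\Z$ with $h\asymp|b|$. We will bound the three coordinates of the periods one after the other.

We need an elementary remark: a plane arc that is a graph over some line has algebraic intersection number $0$ or $\pm1$ with any generic segment or ray.

\begin{lemma}\label{lem:mult}
The map $\pi:F\to\bar T$ has bounded multiplicity.
\end{lemma}

\begin{proof}
The numbers of preimages of two generic points differ by the algebraic intersection number of a shortest segment between them with $\pi(\partial F)$. The curves $\partial F$ bound the curved thick parts. So $\pi(\partial F)$ consists of boundedly many graphical arcs of bounded length.

If a minimizing segment meets two lifts of such an arc, the two intersection points are at bounded distance in $\bar T$, and hence along the segment. So it meets only boundedly many lifts. By the remark, the number of preimages has bounded oscillation.

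For periodic $v$, the part of $\Sigma_n$ over a disc of fixed radius around $\pi x_v$ has bounded area, by Lemma~\ref{lem:curved}. So the number of preimages is bounded somewhere, and thus everywhere.
\end{proof}

By Lemma~\ref{lem:size}, all scales are $O(|a|)$, and each cylinder has $\lambda_e\in\Lambda'$, $|\lambda_e|\asymp|a|$ and $\ell_e=O(h)$. Hence $x_2(p_n(\gamma))=O(h)$. We may therefore assume that $H'=p_n^{-1}(\Lambda')$ is independent of $n$.

A long cylinder may drift far in the $x_1$-direction. The next lemma shows that all cylinders at the same level drift together.

\begin{lemma}\label{lem:drift}
There are uniformly Lipschitz functions $f=f_n:\R\to\R$, with $h$-periodic derivative, such that $x_1-f(x_2)$ varies by $O(|a|)$ along any lift of a standard loop.
\end{lemma}

\begin{proof}
On a cylinder, $x_2$ is single valued and its gradient is bounded below. Put $d_e=u_e/x_2(u_e)$, a bounded vector orthogonal to $\lambda_e$. By \eqref{eq:cylinder},
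\begin{equation}\label{eq:strip}
X\in\mathrm{const}+x_2d_e+\R\lambda_e+O(|a|),
\end{equation}
and along a radial arc the term $\R\lambda_e$ can be omitted.

Let $I_e$ be the interval between the values of $x_2$ on the two boundary circles. It has length $O(h)$, and misses only $O(|a|)$ of the range of $x_2$ on the cylinder. At each level in $I_e$, the cylinder cuts the level torus of $x_2$ in one simple closed curve, of period $\lambda_e$.

Suppose that an interval $J$ lies, modulo $h$, in both $I_e$ and $I_{e'}$, with $e\ne e'$. The two level curves are disjoint, so $\lambda_{e'}=\pm\lambda_e$. In the level plane, consecutive lifts of the first curve differ by a translation whose component orthogonal to $\lambda_e$ has length $|a||\lambda_n|/|\lambda_e|=O(1)$. As the level runs through $J$, a lift of the second curve stays between two consecutive lifts of the first. The vector $d_e-d_{e'}$ is parallel to the level plane and orthogonal to $\lambda_e$. So \eqref{eq:strip} gives
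\begin{equation}\label{eq:drift}
|d_e-d_{e'}|\,|J|=O(|a|).
\end{equation}

The endpoints of all the $I_e$ cut $\R/h\Z$ into boundedly many intervals. On each of them, put $f'=x_1(d_e)$ for one cylinder $e$ that covers it, or $f'=0$ if there is none. The claim follows from \eqref{eq:strip} and \eqref{eq:drift} for radial arcs in cylinders. All other arcs have length $O(|a|)$.
\end{proof}

For $\gamma\in H'$ the lemma gives $x_1(p_n(\gamma))=O(|a|)$. So we may assume that $H''=p_n^{-1}(\Z\lambda_n)$ is independent of $n$. The following lemma finishes Case (II).

\begin{lemma}
If $\gamma\in H''$, then $p_n(\gamma)=O(1)$.
\end{lemma}

\begin{proof}
Let $d$ be the distance in $\lambda_n^\perp$ to the set of \emph{centres} $\pi(x_v+\Lambda_n)$, with $v$ curved. Fix $R$ so large that the curved thick parts project into $\{d<R\}$, and that each lifted arc of $\gamma$ in them projects into the disc of radius $R$ about one centre.

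Over $\{d>R\}$, the surface $\Sigma_n$ consists locally of finitely many graphs of bounded slope. Let $\alpha$ be the average of $dx_3$ over these sheets, and $\alpha=0$ where there are none. This is a closed 1-form of bounded norm. Sheets do not cross, and they repeat with period $\lambda_n$. Therefore
\begin{equation}\label{eq:average}
\Big|\int_\beta dx_3-\int_{\pi\beta}\alpha\Big|\le|\lambda_n|
\end{equation}
for every path $\beta$ in $\tilde\Sigma_n$ over $\{d>R\}$, however long it is. Choose a cut-off function $\chi$ of bounded gradient, equal to $0$ for $d\le2R$ and to $1$ for $d\ge3R$.

Lift the standard loop $\gamma$ to $\tilde\Sigma_n$. Its projection $\pi\gamma$ is closed. By Lemma~\ref{lem:drift}, it lies in a region
\[
\mathcal R=\{|x_2-c_2|\le Ch,\ \ |x_1-f(x_2)-c_1|\le C|a|\}.
\]
Only boundedly many centres are within $4R$ of $\mathcal R$. The arcs of $\gamma$ in $F$ have almost constant direction, so the part of $\gamma$ over $\{d\le4R\}$ has bounded length. Hence only boundedly many maximal subarcs over $\{d>3R\}$ reach $\{d>4R\}$. We apply \eqref{eq:average} to these, and estimate the rest by its length. This gives
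\[
x_3(p_n(\gamma))=\int_{\pi\gamma}\chi\alpha+O(1).
\]

Now replace the projections of the arcs in curved thick parts by straight segments, which does not change the integral. The new closed curve consists of boundedly many graphical arcs. So its winding number $W$ is bounded, and $W$ vanishes outside $\mathcal R$ if $C$ is large. By Stokes' theorem the integral equals $\int W\,d\chi\wedge\alpha$. The integrand is bounded and supported in boundedly many discs of radius $3R$.
\end{proof}

\subsection*{Case (III): a network of towers}

Again choose $\lambda_n\in\Lambda_n$ converging to $\lambda$. We call the periodic thick parts \emph{towers}, and the components of their complement in $\Sigma'$ \emph{wings}. On a wing, the normal is within $C\delta$ of a constant vector orthogonal to $\lambda$. So the tangential part of $\lambda_n$ is a vector field without zeros. It is almost tangent to the boundary circles, which lie in Scherk ends and have period $\pm\lambda_n$. By the Poincar\'e--Hopf theorem, each wing is an annulus or a torus.

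\begin{lemma}\label{lem:network}
The periods of a component $\Sigma''$ of $\Sigma'$ that contains a tower have rank 3. All wings are annuli, and $p_n(\gamma)\cdot\lambda_n=O(1)$ for each $\gamma\in H$.
\end{lemma}

\begin{proof}
For periodic $v$, consider the outgoing unit vectors orthogonal to $\lambda$ along the ends of $M_v$. They sum to zero, by the residue theorem. They are not all parallel, since $M_v$ does not lie in a slab. So there is $\kappa>0$ such that every unit vector orthogonal to $\lambda$ has inner product at least $\kappa$ with one of them. We take $\delta$ small compared with $\kappa$.

If the rank were less than 3, the height in some direction orthogonal to $\lambda_n$ would be single valued on $\Sigma''$. Take the tower in $\Sigma''$ with the highest base point, and an end along which the height rises at rate at least $\kappa/2$. On the wing containing this end, the height has no critical point. So its maximum is on the boundary, at most $O(1)$ above the base point. But on the part of the wing that converges to the end, the height exceeds that of the base point by an unbounded amount. This contradiction proves the first claim.

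A toroidal wing would lift to an entire graph at bounded distance from a plane. A component of the lift of $\Sigma''$ has points on both sides of this graph and is disjoint from it, which is impossible. So all wings are annuli. In particular, every cylinder has $\lambda_e=\pm\lambda_n$.

Now take a component $v$ of largest scale. If it is curved, then $r_v=O(1)$. If it is flat, then $K_v$ lies in an annulus, so $Y_v$ is a sphere and $\Phi_v$ has a pole. By Lemma~\ref{lem:necks} and the maximality of the scale, this pole is simple, and $r_v\asymp|\lambda_n|$. Thus all scales are $O(1)$, and the last claim follows from \eqref{eq:cylinder}.
\end{proof}

Consider the graph whose vertices are the towers and whose edges are the wings. We may assume that it is independent of $n$. The periods of each tower and each wing lie in $\Z\lambda_n$. By Lemma~\ref{lem:network}, the graph has two simple cycles with periods $\mu_1,\mu_2$ such that $\lambda_n,\mu_1,\mu_2$ are independent.

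Along the $i$-th cycle, join consecutive wings by singular annuli inside the solid tori $Q_v$. This gives a singular torus $S_i$ in $T_n$ with periods $\lambda_n$ and $\mu_i$. Its intersection number with $\gamma\in H$ is
\begin{equation}\label{eq:intersection}
\pm\det\big(\lambda_n,\mu_i,p_n(\gamma)\big)/\operatorname{vol}(T_n).
\end{equation}

To bound this number, push the standard loop $\gamma$ slightly off $\Sigma_n$ along the normal. It then meets $S_i$ only in the caps and the added annuli, which lie in the sets $Q_v$. By Lemma~\ref{lem:curved}, a slightly enlarged $Q_v$, together with the part of $\Sigma_n$ in it, converges smoothly after rescaling. So we can identify these pairs for different $n$, and take the caps, the annuli and the arcs of $\gamma$ in them to be independent of $n$. Then \eqref{eq:intersection} is independent of $n$ as well.

The common kernel of the two homomorphisms \eqref{eq:intersection} is $p_n^{-1}(\Z\lambda_n)$, which is therefore constant. On it, $p_n$ is bounded by Lemma~\ref{lem:network}. This settles Case (III), and completes the proofs of Proposition~\ref{prop:sequence} and Theorem~\ref{thm:main}.

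\section{Surfaces of Large Area}\label{sec:count}

We turn to Theorem~\ref{thm:count}. Let $T=\R^3/\Lambda$ have volume 1. For an admissible basis $B=(a,b,c)$ of determinant 1, let $\sigma$ in the upper half plane be the modulus of $(a,b)$, so that $|\sigma|=|b|/|a|$. We call $(\sigma,y_1,y_2)$ the \emph{shape} of $B$, and put $\tau=|a\times b|$. The shape and $\tau$ determine $B$ up to rotation. Let $\xi_B$ be the $c$-coordinate, a primitive vector of the dual lattice $\Lambda^*$ of length $\tau$.

If $\cP$ is a finite union of basic families, we write $\cP_B$ for the set of its points with basis $B$. The number of components of $\cP_B$ is bounded in terms of $\cP$ alone. By the first variation formula, the area is constant on each of them. So the area takes countably many values on the TPMS in $T$, and is constant on each class.

\begin{lemma}\label{lem:adapted}
The genus $g$ TPMS in $T$ with area at most $A$ form a compact set consisting of finitely many classes.

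Moreover, there is an absolute constant $c_0>0$ with the following property. For each $\eta>0$ there is a finite union $\cP$ of basic families such that every $\Sigma\subset T$ of sufficiently large area has an admissible basis $B$ satisfying:
\begin{enumerate}
\item[(a)] $(\Sigma,B)$ is represented in $\cP$;
\item[(b)] $|\area(\Sigma)/\tau-N|\le\eta$ for some $N\in\{1,\dots,g\}$, and $\cE(\xi_B)\le\eta$;
\item[(c)] $\cE(\xi)\ge c_0\max\{\xi(a)^2,\ \xi(b)^2/|\sigma|\}$ for all $\xi\in\Lambda^*$.
\end{enumerate}
\end{lemma}

We call such a basis \emph{$\eta$-adapted} to $\Sigma$.

\begin{proof}
In a fixed torus, $\Gamma$ has rank 3. So, up to subsequences, a sequence either converges smoothly or falls under Case (I). In the first event, it is represented in one basic family with convergent, hence constant, basis. It then meets only finitely many classes.

Consider Case (I), with the basis $B$ of Proposition~\ref{prop:stack}. The lattice $\Lambda'$ is the period group of any component of $F$, so it does not depend on $\delta$. As $\delta$ is arbitrary and the sets $Q_v$ shrink, $\area(\Sigma_n)/\tau\to N$.

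We also have $\tau\to\infty$. Otherwise $\Lambda'$ is constant along a subsequence. Then $\xi_B$ varies by at most a fixed multiple of $\delta$ on each of the $N$ tori, and by $o(1)$ on each $Q_v$. For small $\delta$, the map $\xi_B:\Sigma_n\to\R/\Z$ would not be onto, although $p_n$ is onto. This proves the first assertion.

If the second assertion fails, choose $\Sigma_n$ of area at least $n$ for which no basis satisfies (a)--(c) with $\cP$ the union of the first $n$ basic families. This sequence falls under Case (I). By Proposition~\ref{prop:stack}, the pairs $(\Sigma_n,B)$ lie in one basic family along a subsequence. It remains to check the two energy estimates.

The cohomology class $\xi_B\circ p_n$ is bounded, and it vanishes on all loops that avoid the necks. So it is a bounded combination of the forms $d\log|z_e|/\log(|t_e|/\varepsilon^2)$, supported on the necks. Their energies tend to zero. The harmonic representative $d(\xi_B\circ X)$ has least energy, so $\cE(\xi_B)\to0$.

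For (c), project one torus of $\Sigma'$ to the flat torus spanned by $a$ and $b$. The closed geodesics parallel to $a$ fill a band of width $\tau/|a|$, and those parallel to $b$ fill one of width $\tau/|b|$. Both widths are at least $|a|\sqrt3/2$, and the caps have diameter $o(|a|)$. So at least half of each band avoids the caps. The Cauchy--Schwarz inequality along these curves bounds $\cE(\xi)$ below by absolute multiples of $\xi(a)^2\tau/|a|^2$ and $\xi(b)^2\tau/|b|^2$. This gives (c).
\end{proof}

We also need to count bases. For $\Lambda=\Z^3$, closely related results are in \cite{Schmidt,HK}.

\begin{lemma}\label{lem:bases}
There is a positive multiple $\mu$ of the measure $(\im\sigma)^{-2}\,d^2\sigma\,dy_1dy_2$, independent of $\Lambda$, with the following property. For each bounded set $\Omega$ of shapes with null boundary, $\Lambda$ has $(\mu(\Omega)+o(1))R^3$ admissible bases with shape in $\Omega$ and $\tau\le R$.

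Moreover, it has $O(R^3/L+R^{3/2})$ admissible bases with $|\sigma|>L\ge1$ and $\tau\le R$, with a constant independent of $L$.
\end{lemma}

\begin{proof}
The positively oriented bases form a coset of $SL_3(\Z)$ in $SL_3(\R)$. In the Iwasawa coordinates given by a rotation $k$, by $\tau$ and by the shape, Haar measure is a multiple of $dk\,\tau^2d\tau\,d\mu$. For shape in $\Omega$ and $\tau\ge1$, we have $|a|\asymp|b|\asymp\tau^{1/2}$ and $|c|=O(\tau^{1/2})$. So multiplying $B$ on either side by a matrix near the identity changes the shape and $\log\tau$ by uniformly small amounts.

Thus, if $\mu(\Omega)>0$, our sets of matrices are well rounded: small two-sided perturbations change their volume by a factor uniformly close to 1. For well rounded sets, the number of lattice points is asymptotic to the volume divided by the covolume \cite{EM,GN}. The case $\mu(\Omega)=0$ follows by enlarging $\Omega$.

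If $|\sigma|>L$ and $\tau\le R$, then $|a|^2\le2R/L$. For given $a$, the plane lattice $\Lambda^*\cap a^\perp$ has covolume $|a|$. So it contains $O(R^2/|a|+1)$ primitive vectors $\xi_B$ of length at most $R$, and each belongs to boundedly many admissible bases. Summing over $a$ gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $T_1$ and $T_2$ be two tori of volume 1, and let $T$ stand for either. Fix $L>1$ and $0<\eta<\min\{1/8,\ c_0/(10gL)\}$, and take $\cP$ as in Lemma~\ref{lem:adapted} for both tori. Admissible bases with the same first plane differ by one of finitely many matrices. So we may enlarge $\cP$ to make (a) hold for all of them at once.

Let $B$ be an admissible basis of $\Lambda$ with $|\sigma|\le L$ and $\tau$ large. We call $\Sigma$ \emph{good for $(B,N)$} if (b) holds with $2\eta$ in place of $\eta$. We claim that every $\eta$-adapted basis $B'$ of such a surface has the same first plane as $B$.

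Indeed, (c) for $B'$ gives $\xi_B(a')=0$, so $|a'|\ge|a|$. Comparing areas gives $\tau'\le4g\tau$. Hence
\[
|\sigma'|\le\frac{2\tau'}{\sqrt3\,|a'|^2}\le5g|\sigma|\le5gL .
\]
Now (c) gives $\xi_B(b')=0$, as claimed.

It follows that a good surface satisfies (b) with $\eta$ itself. So the surfaces that are good for $(B,N)$ form an open and closed set, that is, a union of classes. They are all represented in $\cP_B$, and each is good for only one plane and one $N$.

\medskip

We now count these classes in a way that does not refer to $\Lambda$. For any admissible $B$ of determinant 1, consider the components of the subset of $\cP_B$ on which (b) holds with the given $N$. Join two components if they represent a common surface, up to translation. Let $n_N(B)$ be the number of resulting groups. By Lemma~\ref{lem:definable}, this is a bounded definable function of the shape and of $\tau$.

If $B$ is a basis of $\Lambda$ as above, these components are compact, by Lemma~\ref{lem:adapted} and the properness shown in the proof of Theorem~\ref{thm:main}. So $n_N(B)$ is exactly the number of classes that are good for $(B,N)$.

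By o-minimality, for each shape the function $n_N$ takes a constant value $n_N^\infty$ for all $\tau$ beyond some threshold. This value and the threshold are definable functions of the shape, hence continuous outside a closed null set. Lemma~\ref{lem:bases} therefore gives
\[
\sum_{|\sigma|\le L,\ \tau\le R}n_N(B)=(I_N+o(1))R^3,\qquad I_N=\int_{|\sigma|\le L}n_N^\infty\,d\mu ,
\]
where the sum is over admissible bases of $\Lambda$. The numbers $I_N$ are the same for $T_1$ and $T_2$. Apart from a null set of shapes, each plane belongs to exactly four admissible bases.

\medskip

It remains to bound the classes of large area that are not good for any $(B,N)$. A surface in such a class has an $\eta$-adapted basis $B$ with $|\sigma|>L$. Let $B^0$ be a $\frac14$-adapted basis, with respect to a union $\cP^0$ that does not depend on $L$. Then $|\sigma^0|>L$ as well. Otherwise (c) for $B^0$ would force $\xi_B$ to vanish on $a^0$ and $b^0$, and we would have $|\sigma|=|\sigma^0|\le L$.

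Each $B^0$ accounts for boundedly many classes, and has $\tau^0\le2A$ if the area is at most $A$. By Lemma~\ref{lem:bases}, there are at most $(C/L+o(1))A^3$ such classes, with $C$ independent of $L$.

A class that is good for $(B,N)$ has area between $(N-\eta)\tau$ and $(N+\eta)\tau$. Altogether,
\[
\sum_{N=1}^g\frac{I_N}{4(N+\eta)^3}\le\liminf_{A\to\infty}\frac{Z_g(T,A)}{A^3}\le\limsup_{A\to\infty}\frac{Z_g(T,A)}{A^3}\le\sum_{N=1}^g\frac{I_N}{4(N-\eta)^3}+\frac CL .
\]
In particular these limits are finite, and
\[
\limsup_{A\to\infty}\frac{Z_g(T_1,A)}{A^3}\le\Big(\frac{1+\eta}{1-\eta}\Big)^3\liminf_{A\to\infty}\frac{Z_g(T_2,A)}{A^3}+\frac CL .
\]
Letting $L\to\infty$, we see that the limit $c_g$ exists and does not depend on the torus. The formula for other volumes follows by scaling.

\medskip

Finally, positivity follows from Traizet's construction \cite{Traizet}, which we use only here. For each $g\ge3$, he finds a non-degenerate balanced configuration of necks, and opens it for all lattices near the corresponding degenerate one. In our notation, there are an integer $N$ and a non-empty open set $\Omega$ of shapes with the following property. If $B$ has shape in $\Omega$ and $\tau$ is large, then $\R^3/B\Z^3$ contains a TPMS of genus $g$ made of $N$ graphs over the torus spanned by $a$ and $b$, minus small discs, joined by catenoidal necks. As $\tau\to\infty$, the graphs flatten and the necks shrink relative to $|a|$.

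These surfaces satisfy (b) for large $\tau$, as in the proof of Lemma~\ref{lem:adapted}. We may take $\Omega$ bounded and $L$ large. Then $I_N\ge\mu(\Omega)>0$, and so $c_g>0$.
\end{proof}

\end{document}
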